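\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,titlesec}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{corr}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}

\titleformat{\subsubsection}[runin]{\itshape}{\thesubsubsection}{5pt}{}[\ --]
\renewcommand{\thesubsubsection}{(\alph{subsubsection})}

\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\CK}{CK}
\DeclareMathOperator{\SB}{SB}
\newcommand{\SKb}{\mathbf{SK}}
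\newcommand{\SLb}{\mathbf{SL}}
\newcommand{\GLb}{\mathbf{GL}}
\newcommand{\PGLb}{\mathbf{PGL}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\et}{\textup{\'et}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Lb}{\mathbb{L}}
\newcommand{\Zp}{\mathbb{Z}_{(p)}}
\newcommand{\hb}{\overline{h}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\rhokahn}{\rho_{\mathrm{Kahn},A}}

\title{The order of Kahn's invariant of $\SKb_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the group of degree 4 cohomological invariants of the reduced Whitehead group $\SKb_1(A)$ for every central simple algebra $A$ whose index is invertible in the base field. This cyclic group has order $\gcd_i\bigl(i^2\ind A^{\otimes i}\bigr)/\per A$.

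In particular, Kahn's invariant is non-trivial exactly when the index and the period of $A$ differ. Wouters \cite{Wou} had obtained non-triviality for Platonov's examples. The proof uses the commutator map to find generators for a height two oriented cohomology theory of the variety $\SLb_1(A)$.
\end{abstract}

\section{Introduction}

The \textit{reduced Whitehead group} $\SKb_1(A)$ of a central simple algebra $A$ over a field $k$ is the group of elements of reduced norm 1 modulo commutators. It vanishes for square-free index by a theorem of Wang \cite{Wan}, and Platonov found the first algebras for which it does not \cite{Pla}. Suslin predicted that for any other index it becomes non-trivial over a suitable field extension \cite{Sus1}. This was confirmed by Merkurjev when $4\mid\ind A$ \cite{Mer3}, and recently by Baek and Merkurjev in general \cite{BM}.

Suslin's plan was to detect $\SKb_1(A)$ in Galois cohomology of degree 4. Suppose $\ind A\in k^\times$, and write $\Inv^4(\SKb_1(A))$ for the group of families of homomorphisms
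\[ SK_1(A_F)\to H^4(F,\mu_{\ind A}^{\otimes 3}) \]
which are natural in the field extension $F$ of $k$. Kahn showed that this group is finite cyclic \cite{Kah}. Its canonical generator is \textit{Kahn's invariant} $\rhokahn$. Wouters uses it as a yardstick for the invariants of Suslin and Kahn with values in quotients of $H^4$: after multiplication by the period, these become multiples of $\rhokahn$ \cite[\S 4.1]{Wou}.

The order of $\rhokahn$ was known in few cases. Kahn gave upper bounds. For a biquaternion division algebra the order is 2, by the work of Rost and Merkurjev \cite{Mer1,Mer2}, and the same holds whenever $\per A=2<\ind A$ \cite{Kah}. Wouters proved non-triviality for Platonov's products of two symbol algebras of degree $n$ over $k_0((t_1))((t_2))$, with $k_0$ a $p$-adic field containing enough roots of unity. He found the order to be $n$ when $n$ is square-free \cite[\S 4.1 (c)]{Wou}.

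Here we settle the question for all such $A$ and all base fields. The answer (Theorem \ref{thm:main}) is
\begin{equation}\label{eq:main}
\Inv^4(\SKb_1(A))\cong \Zb\Big/\frac{N(A)}{\per A},\qquad\text{where}\quad N(A)=\gcd_{i\geq 1}\bigl(i^2\ind A^{\otimes i}\bigr).
\end{equation}
Thus $\rhokahn\neq 0$ if and only if $\ind A\neq\per A$. It also follows that the non-triviality in Suslin's conjecture can always be seen in $H^4$ when the index is invertible (Remark \ref{rem:suslin}). We do not treat the wild case, where the characteristic divides the index.

Section \ref{sec:recall} collects the tools. As in Kahn's work, the problem is to decide which multiples of a third Chern class on $G=\SLb_1(A)$ are defined over $k$ in motivic cohomology. One can answer this for classes coming from $K_1(G)$. The obstruction to coming from $K_1(G)$ lies in the connective $K$-group $\CK^4(G)$. In Section \ref{sec:height}, we show that this group acquires no new elements under field extensions, by proving that a height two theory of $G$ is generated by one class. In Section \ref{sec:order}, this lets us compare $A$ with the generic division algebra and deduce \eqref{eq:main}.

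Several ideas in Section \ref{sec:height} have precedents. Morava $K$-theories were used to control cycles of small codimension by Sechin and Semenov \cite{SS}. Working modulo anisotropic varieties is in the spirit of Vishik \cite{Vis}. For prime degree, the Chow ring of $G$ was computed by Karpenko and Merkurjev \cite{KM}, and Baek and Merkurjev also detect a class of codimension $p+1$ by passing to prime index $p$. Finally, Proposition \ref{prop:cyclic} is modelled on the computation of Ravenel and Wilson for Eilenberg--MacLane spaces \cite{RW}.

\subsubsection*{Notations}
The following conventions are in force.
\begin{itemize}
\item $p$ is a prime invertible in $k$. All $K$-groups, Chow groups, motivic cohomology groups and cobordism groups are localised at $p$. Schemes are quasi-projective over a field.
\item $H^{a,b}(V)=H^a(V,\Zp(b))$ is motivic cohomology, and $H^{a,b}_\et(V)$ is its \'etale version. An index $s$ denotes base change to a separable closure $k_s$.
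\item For an algebraic group $G$, a tilde on a cohomology group of $G$ (or $G\times V$) denotes the \textit{reduced} subgroup, i.e.\ the kernel of restriction to $1$ (or $1\times V$).
\item $\SB(A)$ is the Severi--Brauer variety of $A$. The generalised Severi--Brauer variety $\SB(r,A)$ has an $F$-point if and only if $\ind A_F$ divides $r$. We write $\SLb_m(A)$ for $\SLb_1(M_m(A))$.
\end{itemize}

\section{Known results and first consequences}\label{sec:recall}

In this section $A$ is a central simple $k$-algebra of degree $n$, and $G=\SLb_1(A)$. The three lemmas are formal consequences of the results that we quote.

\subsection{The variety $\SLb_1(A)$}\label{sec:variety}

\subsubsection{Split forms}
Take a vector bundle $J$ of rank $n$ on a smooth variety $X$. The tautological automorphism of $J$ gives a class $\alpha_J\in K_1(\SLb(J))$, and its exterior powers give classes $\lambda_J^i$. The Chern classes $c_i(\alpha_J)\in H^{2i-1,i}(\SLb(J))$, for $2\leq i\leq n$, identify the motive of $\SLb(J)$ with
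\begin{equation}\label{eq:motive}
M(X)\otimes\bigotimes_{i=2}^n\bigl(\Zb\oplus\Zb(i)[2i-1]\bigr).
\end{equation}
Moreover
\begin{equation}\label{eq:kone}
K_1(\SLb(J))=K_1(X)\oplus\bigoplus_{i=1}^{n-1}K_0(X)\,\lambda_J^i .
\end{equation}
See \cite{Sus2,Pus,Lev1}; the case of a trivial bundle implies the general one by Mayer--Vietoris. For $\SLb_n$ over a field we write $\alpha$, $\lambda^i$ and $c_i$. On $K_1$, the Chern character is given by $\ch_i=(-1)^{i-1}c_i/(i-1)!$. We put $\gamma_i=\ch_i(\alpha)$, so that $\gamma_1=0$, $\gamma_2=-c_2$ and $\gamma_3=c_3/2$.

\subsubsection{Twisted forms}
For $X=\SB(A)$ one has $G\times X=\SLb(J)$, where $J$ is the dual of the tautological bundle. As $J_s\cong\mathcal O(1)^n$, over $k_s$ we get
\begin{equation}\label{eq:twist}
\alpha_J=[\mathcal O(1)]\,\alpha\quad\text{and}\quad\lambda_J^i=[\mathcal O(i)]\,\lambda^i .
\end{equation}
The image of $\Pic X$ in $\Pic X_s$ is generated by $\mathcal O(\per A)$ \cite[\S 5.4]{GS}. The image of $K_0(X)$ in $K_0(X_s)$ has basis $\ind(A^{\otimes i})[\mathcal O(-i)]$ for $0\leq i<n$ \cite[\S 8]{Qui}.

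We have $\widetilde K_0(G)=0$ \cite{Pan}. For $n\geq 2$, the group $H^{3,2}(G)=A^1(G,K_2)$ maps isomorphically to $H^{3,2}(G_s)=\Zp c_2$ \cite[Part 2]{GMS}. So $c_2$ is always defined over $k$.

\subsubsection{Invariants}
Let $A^0(G,H^4)$ be the group of classes in $H^4(k(G),\Qb_p/\Zb_p(3))$ which are unramified on $G$. By Merkurjev \cite[Thm.\ 2.3]{Mer2}, evaluation at the generic point identifies the $p$-primary degree 4 invariants of $G$ of bounded exponent with the \textit{multiplicative} elements of $A^0(G,H^4)$. These are the $u$ with $m^*u=p_1^*u+p_2^*u$ on $G\times G$, where $m$ is the multiplication. The norm residue theorem \cite{Voe} shows that $H^4(F,\mu_{p^r}^{\otimes3})$ is the $p^r$-torsion of $H^4(F,\Qb_p/\Zb_p(3))$. It also gives the exact sequence used by Kahn \cite{Kah}:
\begin{equation}\label{eq:kahn}
0\to H^{5,3}(G)\to\widetilde H^{5,3}_\et(G)\to\widetilde A^0(G,H^4)\to\CH^3(G).
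\end{equation}

\subsection{Connective $K$-theory}

For smooth $V$, the $K$-theory spectrum has a natural tower $\cdots\to K^{(1)}(V)\to K^{(0)}(V)=K(V)$, the slice tower. Its $j$-th layer has homotopy groups $\pi_m=H^{2j-m,j}(V)$ \cite{Lev2}. We set $K^{(j)}=K$ for $j<0$. For $r$ prime to $p$, the Adams operation $\psi^r$ acts on the tower, by $r^j$ on the $j$-th layer. The Chern character splits the tower rationally \cite{Rio}. Put
\[ \CK^j(V)=\pi_0K^{(j)}(V)\quad\text{and}\quad\Pi(V)=\pi_1\bigl(K^{(2)}(V)/K^{(4)}(V)\bigr). \]
These groups sit in exact sequences
\begin{gather}
H^{5,3}(V)\to\Pi(V)\to H^{3,2}(V),\label{eq:pi1}\\
\pi_1K^{(2)}(V)\to\Pi(V)\to\CK^4(V)\to\CK^2(V).\label{eq:pi2}
\end{gather}
The map $\ch_3:\Pi(V)\to H^{5,3}(V)\otimes\Qb$ extends the natural map on $H^{5,3}(V)$, and agrees on $\pi_1K^{(2)}(V)$ with the Chern character of $K_1(V)$.

The first two layers correspond to rank and determinant. Hence $\pi_1K^{(j)}(V)=K_1(V)$ for $j\leq1$, classes of determinant 1 lift to $\pi_1K^{(2)}(V)$, and $\CK^j(V)\subset K_0(V)$ for $j\leq2$. In particular
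\begin{equation}\label{eq:cklow}
\widetilde{\CK}{}^j(G)=0\quad\text{for } j\leq 2 .
\end{equation}

\begin{lemma}\label{lem:chow}
We have $\CH^j(G)=0$ for $1\leq j\leq p$, and $\CH^{p+1}(G)$ is cyclic. A generator of the latter remains a generator after field extension, and after restriction along a standard embedding $\SLb_{m'}(D)\subset\SLb_m(D)=G$.
\end{lemma}

\begin{proof}
Since $\widetilde K_0(G)=0$, the group $\CH^j(G)$ with $j>0$ is killed in the spectral sequence of the tower by differentials from the groups $H^{2i-1,i}(G)$ with $2\leq i<j$. Because of the Adams operations, such a differential vanishes unless $p-1$ divides $j-i$. This gives the first claim, and a natural surjection $H^{3,2}(G)\to\CH^{p+1}(G)$. The two restrictions in the statement are surjective on $H^{3,2}$.
\end{proof}

\subsection{Algebraic cobordism}\label{sec:cob}

\subsubsection{General properties}
Let $\Omega^j(V)=\MGL^{2j,j}(V)$, and let $\Lb$ be the Lazard ring localised at $p$. In characteristic 0 this is the theory of Levine and Morel \cite{LM}. In any characteristic different from $p$ it is an oriented cohomology theory with value $\Lb$ on fields. For smooth $V$ one has $\MGL^{a,b}(V)=0$ if $a>2b$, $\Omega^j(V)=0$ if $j>\dim V$, and $\Omega^*(V)\otimes_\Lb\Zp=\CH^*(V)$ \cite{Hoy,LT}.

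The theory extends to a Borel--Moore theory $\Omega_*$ on singular schemes, with proper push-forwards and smooth pull-backs \cite{Deg}. It is compatible with passage to generic fibres. For $Z'\subset Z$ closed, the vanishing above gives an exact sequence
\[ \Omega_*(Z')\to\Omega_*(Z)\to\Omega_*(Z\setminus Z')\to0 . \]

Let $h=\Omega\otimes_\Lb R$ for an $\Lb$-algebra $R$. We filter $h(V)$, and its quotients, by the $R$-submodules $\Fcal^j$ generated by the $\Omega^i(V)$ with $i\geq j$. This finite filtration is multiplicative and preserved by pull-backs. We have $\Fcal^0=h(V)$, and lifts of generators of $\CH^j(V)$ generate $\Fcal^j/\Fcal^{j+1}$.

\begin{lemma}\label{lem:devissage}
\begin{enumerate}[(i)]
\item If $q:W\to Z$ is proper and each fibre $W_z$ has a $k(z)$-point, then $q_*:h(W)\to h(Z)$ is surjective.
\item Let $f:W\to B$ be a smooth morphism of smooth varieties. If the classes $e_i\in h(W)$ generate the $R$-module $h(W_b)$ for every point $b\in B$, then they generate $h(W)$ over $h(B)$.
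\end{enumerate}
\end{lemma}

\begin{proof}
We use noetherian induction. In (i), $q$ has a section over a non-empty open $U\subset Z_{\mathrm{red}}$, and a class on $U$ extends to the closure of this section. So modulo the image of $q_*$, every class on $Z$ comes from $Z\setminus U$.

In (ii), we show $h(f^{-1}Z)=\sum e_i\cdot f^*h(Z)$ for $Z\subset B$ closed. By hypothesis, a class on $f^{-1}Z$ agrees with an element of the right hand side over a generic point of $Z$, hence over a non-empty open subset. The difference comes from the preimage of a smaller closed subset.
\end{proof}

\subsubsection{A theory of height two}
Choose polynomial generators $a_i$ of $\Lb$, of degree $-i$, such that the map $\Lb\to\Zp[\beta]$ classifying the multiplicative formal group law sends $a_1$ to $\beta$ and the other $a_i$ to $0$. Then $\MGL/(a_2,a_3,\dots)$ is connective $K$-theory: its cohomology in bidegree $(2j-m,j)$ is $\pi_mK^{(j)}$ \cite{Spi,Hoy,LT}. Write $\beta=a_1$ and $v=a_{p^2-1}$, and send all other generators to $0$. From now on
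\[ E=\Omega\otimes_\Lb\Zp[\beta,v],\qquad R=\Zp[\beta,v^{\pm1}],\qquad h=\Omega\otimes_\Lb R=E[v^{-1}]. \]
We write $[i](x)$ for the $i$-series of the formal group law of $h$. Then
\begin{equation}\label{eq:pseries}
[p](x)\equiv\pm\beta^{p-1}x^p+\cdots \bmod p,\qquad [p](x)\equiv u\,v\,x^{p^2}+\cdots\bmod (p,\beta),
\end{equation}
with $u\in\mathbb F_p^\times$. The second formula holds because the coefficient of $x^{p^2}$ in the universal $p$-series is a polynomial generator of $\Lb$. For degree reasons, the law is congruent to $x+y$ modulo $\beta$ and terms of degree at least $p^2$.

\begin{lemma}\label{lem:vtorsion}
For smooth $V$ we have $E^*(V)/v=\CK^*(V)$, and multiplication by $v$ is injective on $E^j(V)$ for $j\leq p^2$.
\end{lemma}

\begin{proof}
Let $\mathbf E=\MGL/(a_i: i\neq1,p^2-1)$. Killing one generator at a time preserves the vanishing in bidegrees $a>2b$. Therefore $\mathbf E^{2j,j}(V)=E^j(V)$, and likewise $\CK^*(V)=E^*(V)/v$. With $i=j-(p^2-1)\leq1$, we get an exact sequence
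\[ \mathbf E^{2i-1,i}(V)\to K_1(V)\to E^j(V)\xrightarrow{\ v\ }E^i(V). \]
So it suffices that $\MGL^{2i-1,i}(V)\to K_1(V)$ be surjective. Multiplying by powers of $\beta$, we reduce to $i=1$. This case is the Conner--Floyd argument (cf.\ \cite{PPR}). Namely $K_1(V)=[S^1\wedge V_+,\mathrm{BGL}]$, and the first Chern class in $\MGL^{2,1}(\mathrm{BGL})$ defines a map $K_1(V)\to\MGL^{1,1}(V)$. In $K$-theory, the first Chern class of a bundle is its rank minus its dual. Hence the composite $K_1(V)\to K_1(V)$ is, up to sign, the duality involution.
\end{proof}

\section{The height two theory of $\SLb_1(A)$}\label{sec:height}

Call $\eta\in\Omega^{p+1}(\SLb_1(A))$ \textit{basic} if its image generates $\CH^{p+1}(\SLb_1(A))$. This property is preserved by the restrictions of Lemma \ref{lem:chow}. Our aim is to show that a basic class generates $h(\SLb_1(A))$ when $\ind A$ is a power of $p$.

\subsection{Division algebras}\label{sec:division}

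In this subsection $D$ is a central division $k$-algebra of degree $n=p^e>1$. We put $G=\SLb_1(D)$, $P=\PGLb_1(D)$ and $Y=\SB(n/p,D)$. We view $P$ as the complement of the hypersurface $\Nrd=0$ in $\Pb(D)=\Pb^{n^2-1}$, and we let $x=c_1(\mathcal O(1))$.

\subsubsection{Discarding points}
Call a $k$-scheme $Z$ \textit{negligible} if there is no $z\in Z$ for which $D_{k(z)}$ is a division algebra. The hypersurface $\Nrd=0$ is an example. For negligible $Z$, the map $h(Z\times Y)\to h(Z)$ is surjective by Lemma \ref{lem:devissage} (i). Let $I\subset R$ be the image of the push-forward $h(Y)\to h(\Spec k)$; it is a graded ideal.

\begin{lemma}\label{lem:ideal}
The ideal $I$ contains powers of $p$ and of $\beta$. Hence either $I=R$ or $I\subset(p,\beta)$. The second case holds if $n=p$.
\end{lemma}

\begin{proof}
A separable maximal subfield of $D$ shows $n\in I$. The class $[n](x)\,x^{n^2-1-n}$ on $\Pb(D)$ comes from the hypersurface $\Nrd=0$, so its push-forward to $\Spec k$ lies in $I$. By \eqref{eq:pseries}, this push-forward is $\pm\beta^{n-1}$ modulo $p$. This proves the first claim. The second follows since all non-zero homogeneous elements of $R/(p,\beta)$ are invertible.

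If $n=p$, then $\dim Y=p-1<p^2-1$. So $I$ is generated by degrees of closed points of $Y$ and by multiples of $\beta$.
\end{proof}

For the rest of \S\ref{sec:division} we assume $I\subset(p,\beta)$. Let $\kappa$ be an algebraic closure of $\mathbb F_p$, made into an $R$-algebra by $\beta\mapsto0$ and $v\mapsto1$. Define
\[ \hb(Z)=\coker\bigl(h(Z\times Y)\to h(Z)\bigr)\otimes_R\kappa . \]
This theory inherits pull-backs, push-forwards, products, homotopy invariance, the projective bundle formula and the localisation sequence. We have $\hb(\Spec k)=\kappa$, and removing a negligible closed subscheme does not change $\hb$. So for smooth $T$,
\begin{equation}\label{eq:pgl}
\hb(P\times T)=\hb(\Pb(D)\times T)=\hb(T)[x]/(x^{n^2}).
\end{equation}
The formal group $\Phi$ of $\hb$ has height 2 by \eqref{eq:pseries}.

\subsubsection{The commutator map}
Consider the morphism
\[ c:P\times P\to G,\qquad (a,b)\mapsto aba^{-1}b^{-1}. \]

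\begin{prop}\label{prop:comm}
For every smooth $T$, the map $c^*:\hb(G\times T)\to\hb(P\times P\times T)$ is injective, and $\hb(G)\otimes_\kappa\hb(T)\to\hb(G\times T)$ is bijective.
\end{prop}

\begin{proof}
Let $s_1,\dots,s_n$ be the coefficients of the reduced characteristic polynomial, with $s_i$ of degree $i$. Define $Z\subset\Pb(D)\times G$ by the equations
\[ s_i(a)=s_i(g^{-1}a),\qquad 1\leq i\leq n-1 . \]
It is the zero scheme of a section of $\bigoplus_{i=1}^{n-1}\mathcal O(i)$. So the top Chern class $\prod_{i=1}^{n-1}[i](x)$ comes from $\hb(Z)$. If $p^r$ exactly divides $i$, then $[i](x)$ is a unit times $x^{p^{2r}}$. The product is therefore a unit times $x^d$, where
\[ d=\sum_{r=0}^{e-1}(p-1)p^{e-r-1}p^{2r}=\frac{n(n-1)}p\leq n^2-1 . \]
Hence $x^{n^2-1}$ comes from $\hb(Z)$ as well. Its push-forward to $G$ is 1.

Next let $W\subset\Pb(D)\times\Pb(D)\times G$ consist of the $(a,b,g)$ with $(a,g)\in Z$ and $g^{-1}ab=ba$. Take a point $z=(a,g)$ of $Z$ such that $D_{k(z)}$ is a division algebra. Since $\Nrd(g)=1$, the elements $a$ and $g^{-1}a$ have the same reduced characteristic polynomial, and so the same irreducible minimal polynomial. They are conjugate by Skolem--Noether, which means that $W_z$ has a $k(z)$-point. Lemma \ref{lem:devissage} (i) now applies to $W\sqcup(Z\times Y)\to Z$, and shows that $\hb(W)\to\hb(Z)$ is surjective.

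We thus obtain a class $w$ in $\hb(\Pb(D)^2\times G)=\hb(P\times P\times G)$ which comes from $W$ and satisfies $\pi_*w=1$, where $\pi$ is the projection along $\Pb(D)^2$. Over $P\times P$, the underlying variety of $W$ is the graph of $c$. So for $f\in\hb(G\times T)$ we have $w\cdot\pi^*f=w\cdot c^*f$ on $P\times P\times G\times T$, and consequently
\[ f=\pi_*(w\cdot c^*f). \]
This proves the injectivity of $c^*$. By \eqref{eq:pgl}, $c^*f$ is a polynomial in the two hyperplane classes $x,y$ with coefficients in $\hb(T)$. So the formula also shows that the classes $\pi_*(wx^iy^j)\in\hb(G)$ generate $\hb(G\times T)$ over $\hb(T)$. Finally, $\hb(G)\otimes\hb(T)$ injects into $\hb(P\times P)\otimes\hb(T)=\hb(P\times P\times T)$, hence into $\hb(G\times T)$.
\end{proof}

\subsubsection{A finite group scheme}
By Proposition \ref{prop:comm} and \eqref{eq:pgl}, the functor $V\mapsto\Spec\hb(V)$ preserves products of copies of $G$ and $P$. We get finite connected $\kappa$-group schemes
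\[ \Gcal=\Spec\hb(G)\quad\text{and}\quad\Pcal=\Spec\hb(P). \]
Conjugation gives an action of $\Pcal$ on $\Gcal$ by group automorphisms, and $c$ gives a morphism $\Pcal\times\Pcal\to\Gcal$. They satisfy
\begin{equation}\label{eq:commid}
c(aa',b)={}^a c(a',b)\cdot c(a,b),\qquad c(b,a)=c(a,b)^{-1},\qquad c(a,a)=1 .
\end{equation}
The multiplication of $P$ pulls $\mathcal O(1)$ back to $\mathcal O(1,1)$, so $\Pcal$ is the $n$-torsion subgroup $\Phi[n]$.

\begin{prop}\label{prop:cyclic}
The ring $\hb(G)$ is the group algebra over $\kappa$ of a non-trivial cyclic $p$-group.
\end{prop}

\begin{proof}
We use standard facts on commutative group schemes and $p$-divisible groups \cite{Dem}. The map $G\to P$ factors through $\GLb_1(D)$. This variety is open in an affine space, so $\hb(\GLb_1(D))=\kappa$. Hence $\Gcal\to\Pcal$ is trivial, and $\Gcal$ is commutative.

\textit{Step 1: $\Hom(\Gcal,\mathbb G_a)=0$.} The dual of the $p$-divisible group $\Phi$ is connected of dimension 1. So $\Pcal$ is unipotent, and $\Hom(\Pcal,\mathbb G_a)$, the Lie algebra of its Cartier dual, has dimension 1. It is spanned by $x^{q}$ with $q=n^2/p$, because the group law is $x+y$ modulo $(x^p,y^p)$.

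If the representation $\Hom(\Gcal,\mathbb G_a)$ of $\Pcal$ is non-zero, it contains an invariant vector $z\neq0$. By \eqref{eq:commid}, $c^*z$ is bi-additive and antisymmetric. So $c^*z=\mu\,x^qy^q$, and $\mu\neq0$ by Proposition \ref{prop:comm}. For odd $p$ this contradicts antisymmetry.

For $p=2$, let $C$ be the variety of triples $(\ell,a,b)$, where $\ell\subset\Pb(D)$ is a line through $1$ and $a,b\in\ell$. It is smooth and projective of dimension $n^2=2q$. As $a$ and $b$ commute, $c^*z$ pulls back to zero outside a negligible closed subset of $C$, hence on $C$. On the other hand, exactly one line through 1 meets two general linear subspaces of codimension $q$ in $\Pb^{2q-1}$. So $x^qy^q$ has degree 1 on $C$, and again $\mu=0$.

It follows that $\Gcal$ is diagonalisable: $\hb(G)=\kappa[M]$ for a finite abelian $p$-group $M$. The connected group $\Pcal$ acts trivially on $M$.

\textit{Step 2: $M$ is cyclic.} Let $\chi\in M$ with $\chi^p=1$. By \eqref{eq:commid}, $f=c^*\chi$ is bimultiplicative. As $f^p=1$, it factors in each variable through $\Pcal/p\Pcal\cong\Phi[p]$. So we can view $f$ in $\kappa[s,t]/(s^{p^2},t^{p^2})$. The lowest homogeneous part of $f-1$ is bi-additive, hence a combination of $st$, $st^p$, $s^pt$ and $s^pt^p$. Since $f(s,s)=1$ and $p+1<p^2$, we find
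\[ f-1\in\kappa\,\omega+(s,t)^{p+2},\qquad\text{where }\omega=st^p-s^pt . \]
Now $\omega^p=0$ and $(s,t)^{2p^2-1}=0$. Hence any product of $2p-2$ elements of $\kappa\omega+(s,t)^{p+2}$ vanishes. If $M$ contained independent elements $\chi,\chi'$ of order $p$, the non-zero element $(\chi-1)^{p-1}(\chi'-1)^{p-1}$ would lie in the kernel of $c^*$. This is excluded by Proposition \ref{prop:comm}.

\textit{Step 3: $M\neq1$.} The closure of $G$ in $\Pb(D\oplus k)$ has negligible boundary. So there is a push-forward $\hb(G)\to\kappa$, and it sends the class of the point $1$ to $1$. This class is therefore a non-zero nilpotent element.
\end{proof}

\subsection{Arbitrary algebras}

Now let $A$ be any central simple $k$-algebra whose index is a power of $p$. Let $G=\SLb_1(A)$, and let $\eta$ be a basic class.

\begin{lemma}\label{lem:eta}
If $A$ is not split, the image of $\eta$ in $h(G)\otimes_R\kappa$ does not lie in $\Fcal^{p+2}$. In particular $\CH^{p+1}(G)\neq0$.
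\end{lemma}

\begin{proof}
There is a field extension over which $A$ has index $p$. By Lemma \ref{lem:chow}, we may thus assume that $A$ is a division algebra of degree $p$. Then \S\ref{sec:division} applies by Lemma \ref{lem:ideal}. The maximal ideal of $\hb(G)$ is $\mathfrak m=\kappa\eta+\Fcal^{p+2}$ by Lemma \ref{lem:chow}. If $\eta\in\Fcal^{p+2}$, then $\mathfrak m^{p-1}=0$, because $(p+2)(p-1)>p^2-1=\dim G$. This contradicts Proposition \ref{prop:cyclic}.
\end{proof}

\begin{thm}\label{thm:gen}
The $R$-algebra $h(G)$ is generated by $\eta$.
\end{thm}

\begin{proof}
Write $A=M_m(D)$ with $D$ a division algebra of degree $n$. We argue by induction on $n$ and then on $m$, for all base fields at once. The case $n=m=1$ is trivial.

Suppose $m\geq2$. Taking the first column gives a smooth morphism from $G$ onto the variety $U$ of unimodular columns. This is open in the affine space $D^m$, so $h(U)=R$. For any field $F\supset k$, the group $GL_m(D_F)$ is transitive on $U(F)$, and it has the same reduced norms as $GL_{m-1}(D_F)$. So $G(F)$ is transitive too. The fibre over $u\in U$ is therefore a translate of the product of $\SLb_{m-1}(D)_{k(u)}$ and an affine space. By Lemma \ref{lem:chow} and induction, its cohomology is generated by $\eta$. Lemma \ref{lem:devissage} (ii) concludes this case.

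Suppose $m=1<n$, and take $Y$ and $I$ as in \S\ref{sec:division}. At all points of $Y$ the index of $D$ is less than $n$. By induction and Lemma \ref{lem:devissage} (ii), the powers of $\eta$ generate $h(G\times Y)$ over $h(Y)$. Hence
\begin{equation}\label{eq:image}
I\cdot h(G)\ \subset\ \operatorname{im}\bigl(h(G\times Y)\to h(G)\bigr)=I\cdot R[\eta].
\end{equation}
If $I=R$, we are done. Otherwise $I\subset(p,\beta)$, and \eqref{eq:image} shows $\hb(G)=h(G)\otimes_R\kappa$. The maximal ideal $\mathfrak m=\Fcal^{p+1}$ of this ring is principal by Proposition \ref{prop:cyclic}, and $\eta\notin\mathfrak m^2$ by Lemma \ref{lem:eta}. So $\eta$ generates $h(G)\otimes_R\kappa$. The graded module $Q=h(G)/R[\eta]$ thus satisfies $Q=(p,\beta)Q$. It is killed by $I$, hence by a power of $(p,\beta)$ (Lemma \ref{lem:ideal}). So $Q=0$.
\end{proof}

\begin{corr}\label{cor:ck}
For every field extension $F$ of $k$ and $1\leq j\leq p^2$, the map $\CK^j(G)\to\CK^j(G_F)$ is surjective. In particular this holds for $j=4$.
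\end{corr}

\begin{proof}
For $i\leq p^2$, the map $v:\widetilde E^i(G)\to\widetilde E^{i-p^2+1}(G)$ is bijective by Lemma \ref{lem:vtorsion} and \eqref{eq:cklow}. So $E^j(G)=\widetilde h^j(G)$, and the same holds over $F$. Theorem \ref{thm:gen} for $A_F$ shows that $h(G)\to h(G_F)$ is surjective. It remains to note that $\CK^j$ is a quotient of $E^j$.
\end{proof}

\section{Computing the invariant group}\label{sec:order}

\subsection{Multiples of the third Chern class}\label{sec:c3}

In this subsection $A$ is not split, and its degree $n\geq3$ is a power of $p$. We put $G=\SLb_1(A)$ and $X=\SB(A)$. For $z$ in $K_1(G)$ or $\Pi(G)$, define $\varphi(z)\in\Qb$ by
\[ \ch_3(z_s)=\varphi(z)\,\gamma_3\quad\text{in } H^{5,3}(G_s)\otimes\Qb=\Qb\gamma_3 . \]
For $z$ in $H^{5,3}(G)$ or $\widetilde H^{5,3}_\et(G)$, define it by $z_s=\varphi(z)\gamma_3$. These definitions are compatible with each other and with field extensions. Note that $\varphi(c_3)=2$ over a splitting field.

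\subsubsection{Two computations on the Severi--Brauer variety}
The integer $N(A)$ of \eqref{eq:main} enters through $K_1(G)$.

\begin{lemma}\label{lem:kone}
We have $\varphi(K_1(G))=N(A)\Zp$. Moreover $c_2(\xi)$ is divisible by $\per A$ for every $\xi\in K_1(G)$.
\end{lemma}

\begin{proof}
Let $\xi\in K_1(G)$, and write $\xi_s=\sum_{i=1}^{n-1}n_i\lambda^i$ modulo constants. Pull $\xi$ back to $G\times X$. By \eqref{eq:twist}, its coordinates in \eqref{eq:kone} become $n_i[\mathcal O(-i)]$ over $k_s$. They come from $K_0(X)$, so $\ind A^{\otimes i}$ divides $n_i$.

Conversely, $G$ maps to the units of the $i$-th exterior power algebra of $A$. This algebra has degree $\binom ni$ and is Brauer-equivalent to $A^{\otimes i}$ \cite[\S 3.A]{KMRT}. The action of $G$ on its simple module gives a class which becomes $\ind(A^{\otimes i})\lambda^i$ over $k_s$.

Newton's formula expressing exterior powers through Adams operations gives
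\[ \ch_j(\lambda^i)=\sum_{r=1}^i(-1)^{r-1}\binom n{i-r}r^{j-1}\,\gamma_j . \]
Since $\ind A^{\otimes(i-r)}$ divides $\binom n{i-r}$, the integer $\ind(A^{\otimes i})\binom n{i-r}$ is a multiple of $\ind A^{\otimes r}$. By triangularity, the coefficients of $\gamma_j$ in $\ch_j(K_1(G))$ form the ideal generated by the $r^{j-1}\ind A^{\otimes r}$ with $1\leq r<n$. This ideal contains $n$, so allowing all $r\geq1$ does not change it. For $j=3$ it is generated by $N(A)$. For $j=2$ its generators are multiples of $\per A$.
\end{proof}

\begin{lemma}\label{lem:period}
If $z\in\Pi(G)$ or $z\in\widetilde H^{5,3}_\et(G)$, then $\varphi(z)\in\per(A)\Zp$.
\end{lemma}

\begin{proof}
By \eqref{eq:motive}, we have $\widetilde H^{3,2}(G\times X)=\Zp c_2(\alpha_J)$ and
\[ \widetilde H^{5,3}(G\times X)=\widetilde H^{5,3}_\et(G\times X)=\Zp c_3(\alpha_J)\oplus\CH^1(X)\,c_2(\alpha_J). \]
The class $\alpha_J$ has determinant 1. So it defines an element of $\widetilde\Pi(G\times X)$, which maps to a generator of $\widetilde H^{3,2}(G\times X)$. By \eqref{eq:pi1}, this element and $\widetilde H^{5,3}(G\times X)$ generate $\widetilde\Pi(G\times X)$. Note also that $\Pi(\Spec k)=0$, so $z$ is reduced in both cases.

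Let $H$ be the hyperplane class of $X_s$. By \eqref{eq:twist}, $\ch_3(\alpha_J)=c_3(\alpha_J)/2$ becomes $\gamma_3+H\gamma_2$ over $k_s$. Pulling $z$ back to $G\times X$ and extending scalars, we therefore get
\[ \varphi(z)\gamma_3=a\,(\gamma_3+H\gamma_2)+b\,H\gamma_2 \]
with $a\in\Zp$ and $b\in\per(A)\Zp$. Hence $\varphi(z)=a=-b$.
\end{proof}

\subsubsection{Comparison with the generic division algebra}
Let $L$ be the function field of the affine space $A\times A$. It is purely transcendental over $k$, so $N(A_L)=N(A)$ and $\Br(k)\subset\Br(L)$. The two generic elements of $A$ generate a $k$-subalgebra of $A_L$. It is isomorphic to the ring of two generic $n\times n$ matrices, as one sees by comparing relations over $k_s$. Its ring of central quotients is the generic division algebra $A_0$, which has degree $n$ and period $n$ \cite[Ch.\ 14]{Sal}. The centre $k_0$ of $A_0$ is a subfield of $L$, and
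\[ A_0\otimes_{k_0}L\cong A_L . \]
We put $G_0=\SLb_1(A_0)$.

\begin{prop}\label{prop:lattices}
The map $\varphi$ is injective on $\widetilde H^{5,3}_\et(G)$, and every element of this group is multiplicative. Moreover
\[ \varphi\bigl(H^{5,3}(G)\bigr)=N(A)\Zp\quad\text{and}\quad\varphi\bigl(\widetilde H^{5,3}_\et(G)\bigr)=\per(A)\Zp . \]
\end{prop}

The statements on \'etale cohomology are essentially Kahn's \cite{Kah}, and we prove them for completeness. The main point is the inclusion $\varphi(H^{5,3}(G))\subset N(A)\Zp$.

\begin{proof}
\textit{Injectivity.} Let $f:G\to\Spec k$. The classes 1 and $c_2$ define a morphism $\Zp(3)\oplus\Zp(1)[-3]\to Rf_*\Zp(3)$ on the \'etale site of $k$. By \eqref{eq:motive}, its cone has no cohomology in degrees below 5, and has the trivial Galois module $\Zp c_3$ in degree 5. Hilbert 90 then gives an exact sequence, compatible with field extensions:
\begin{equation}\label{eq:etale}
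0\to\widetilde H^{5,3}_\et(G)\to\Zp c_3\xrightarrow{\ d\ }\Br(k).
\end{equation}
In the same way $\widetilde H^{5,3}_\et(G\times G)$ injects into $\widetilde H^{5,3}_\et(G_s\times G_s)$. Since $c_3$ is multiplicative, so are all elements of $\widetilde H^{5,3}_\et(G)$.

\textit{Constructing motivic classes.} By Lemma \ref{lem:kone}, there is $\xi\in K_1(G)$ with $\varphi(\xi)=N(A)$. Then $c_3(\xi)\in H^{5,3}(G)$ satisfies $\varphi(c_3(\xi))=2N(A)$, which suffices for odd $p$. Let $p=2$. The relation $\mathrm{Sq}^2c_2=c_1c_2+c_3$ on $\mathrm{BGL}$ gives $c_3(\xi)\equiv\mathrm{Sq}^2c_2(\xi)$ modulo 2, as products vanish on a suspension. Since $A$ is not split, $c_2(\xi)$ is divisible by 2 (Lemma \ref{lem:kone}). So $c_3(\xi)$ is divisible by 2 in $H^{5,3}(G)$. In all cases $N(A)\in\varphi(H^{5,3}(G))$.

\textit{Bounding motivic classes.} By \eqref{eq:pi2} and \eqref{eq:cklow}, the map $\Pi(G_0)\to\CK^4(G_0)$ is surjective. By Corollary \ref{cor:ck}, so is $\CK^4(G_0)\to\CK^4(G_L)$. Hence $\Pi(G_L)$ is generated by the images of $\pi_1K^{(2)}(G_L)$ and $\Pi(G_0)$. We apply Lemma \ref{lem:kone} to $A_L$ and Lemma \ref{lem:period} to $A_0$, and find
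\[ \varphi\bigl(H^{5,3}(G)\bigr)\subset\varphi\bigl(\Pi(G_L)\bigr)\subset N(A)\Zp+n\Zp=N(A)\Zp . \]

\textit{\'Etale classes.} Consider \eqref{eq:etale} for $A_0$. The class $d(c_3)$ dies over every splitting field, so $d(c_3)=j[A_0]$ for some integer $j$ by Amitsur's theorem \cite[Thm.\ 5.4.1]{GS}. As $N(A_0)$ divides $n$, the construction above shows that $(n/2)c_3$ is defined over $k_0$. Since $[A_0]$ has order $n$, we get $j\in2\Zp$. Passing through $L$, we see that $d(c_3)=j[A]$ holds for $A$ as well. So $(\per A/2)\,c_3$ lies in the kernel of $d$, that is, $\per A\in\varphi(\widetilde H^{5,3}_\et(G))$. The opposite inclusion is Lemma \ref{lem:period}.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{thm:main}
Let $A$ be a central simple algebra over a field $k$ with $\ind A\in k^\times$. Then the cyclic group $\Inv^4(\SKb_1(A))$, and hence Kahn's invariant $\rhokahn$, has order
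\[ \frac{1}{\per A}\,\gcd_{i\geq1}\bigl(i^2\ind A^{\otimes i}\bigr). \]
\end{thm}

\begin{proof}
The functor $\SKb_1(A)$ depends only on the Brauer class of $A$. It is killed by $\ind A$, and it is the direct sum of the functors attached to the primary components of $A$ (see \cite[\S 2.4 (b)]{Wou}). The stated order is likewise the product of the orders for these components. So we may assume $A=M_m(D)$, where $D\neq k$ is a division algebra, $m\geq3$, and both $m$ and $\deg D$ are powers of $p$.

For any field $F\supset k$, the group $[A_F^\times,A_F^\times]$ is then generated by elementary matrices. Each of them lies on an affine line through 1 in $G=\SLb_1(A)$, and unramified classes on an affine line are constant. So every invariant of $G$ factors through $\SKb_1(A)$. By \S\ref{sec:variety} (c), $\Inv^4(\SKb_1(A))$ is thus the group of multiplicative elements of $A^0(G,H^4)$.

We claim that a multiplicative element $u$ has trivial image in $\CH^3(G)$ under \eqref{eq:kahn}. For odd $p$ this group vanishes by Lemma \ref{lem:chow}. For $p=2$ it is cyclic, and it is killed by 2 since $\widetilde K_0(G)=0$ \cite[Ex.\ 15.3.6]{Ful}. Choose $F$ with $\ind A_F=2$. Then $\CH^3(G)\to\CH^3(G_F)$ is injective by Lemmas \ref{lem:chow} and \ref{lem:eta}, while $u_F=0$ by Wang's theorem. This proves the claim.

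Conversely, the image of $\widetilde H^{5,3}_\et(G)$ consists of multiplicative elements. So \eqref{eq:kahn} and Proposition \ref{prop:lattices} give
\[ \Inv^4(\SKb_1(A))\cong\widetilde H^{5,3}_\et(G)/H^{5,3}(G)\cong\per(A)\Zp/N(A)\Zp . \qedhere \]
\end{proof}

\subsection{Non-triviality and examples}

\begin{corr}\label{cor:nontriv}
Suppose $\ind A\in k^\times$.
\begin{enumerate}[(i)]
\item $\rhokahn$ is non-trivial if and only if $\ind A\neq\per A$.
\item Its order divides both $\per A$ and $\ind A/\per A$.
\item If $\per A$ is square-free, its order is the product of the primes $p$ with $p^2\mid\ind A$.
\end{enumerate}
\end{corr}

\begin{proof}
We may assume $\per A=p^e$. Then $N(A)$ is the minimum of the $p^{2j}\ind A^{\otimes p^j}$ for $0\leq j\leq e$. The first of these numbers is $\ind A$, the last is $p^{2e}$, and the $j$-th is at least $p^{e+j}$. All three claims follow.
\end{proof}

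For Platonov's algebras, we can now drop the conditions of \cite{Wou} that $n$ be square-free, that the residue field be local, and that it contain roots of unity.

\begin{corr}
Let $K_1,K_2$ be linearly disjoint cyclic extensions of degree $n\in k^\times$ of a field $k$, with Galois groups generated by $\sigma_1,\sigma_2$. Over $k((t_1))((t_2))$, let $A=(K_1,\sigma_1,t_1)\otimes(K_2,\sigma_2,t_2)$. Then $\Inv^4(\SKb_1(A))\cong\Zb/n$.
\end{corr}

\begin{proof}
An algebra of this shape is a division algebra \cite{Pla}. The power $A^{\otimes i}$ is Brauer-equivalent to an algebra of the same shape, built from the subextensions of degree $n/\gcd(i,n)$. So it has index $(n/\gcd(i,n))^2$. Hence $\per A=n$ and $N(A)=n^2$.
\end{proof}

\begin{rem}\label{rem:suslin}
Suppose $\ind A\in k^\times$ is divisible by $p^2$, and let $D$ be the $p$-primary component of $A$. Over the function field of $\SB(D^{\otimes p})$, the algebra $D$ has period $p$ and keeps its index \cite{SVdB}. By Corollary \ref{cor:nontriv} (i), there is then a field $F\supset k$ and an element of $SK_1(A_F)$ on which a degree 4 invariant, defined over that function field, does not vanish. For invertible index, this refines the theorem of Baek and Merkurjev \cite{BM}, which we have not used.
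\end{rem}

\end{document}
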